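\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sn}{\mathsf n}
\newcommand{\sg}{\mathsf g}
\newcommand{\sF}{\mathsf F}
\newcommand{\lin}{\operatorname{in}}
\newcommand{\lout}{\operatorname{out}}
\newcommand{\Zs}{Z_{\rm sk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{The free energy of decorated maps in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

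\begin{abstract}
We consider maps with $n$ edges and genus $g$ proportional to $n$, decorated by a statistical mechanics model with finitely many states. We prove that the partition function equals $n^{2g}\exp(nf(g/n)+o(n))$, where $f$ is given by a variational formula of Bethe type. The local weights are nonnegative, hard constraints are allowed, and no integrability is assumed. As a consequence, the $(2g)!$ growth of the topological expansion of an irreducible multi-matrix model with nonnegative couplings has an exponential rate throughout the subcritical range.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The enumeration of maps began with the work of Tutte \cite{Tutte} on the sphere, and was extended to surfaces of fixed genus by Bender and Canfield \cite{BC}. In physics, maps are the Feynman diagrams of matrix integrals \cite{BIPZ} and the discrete surfaces of two-dimensional quantum gravity \cite{DGZ}. There the surface usually carries matter, that is, a statistical mechanics model. Starting with Kazakov's solution of the Ising model \cite{Kazakov}, a number of such models have been solved in fixed genus.

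Much less is known when the genus $g$ is proportional to the size $n$. Budzinski and Louf \cite{BL1} identified the local limit of uniform triangulations in this regime, and deduced that their number has the form
\begin{equation}\label{eq:form}
 n^{2g}\exp\bigl(nf(g/n)+o(n)\bigr).
\end{equation}
Their proof uses the Goulden--Jackson recursion \cite{GJ}, which comes from the KP hierarchy, and a classification of the infinite triangulations with a spatial Markov property. For bipartite maps with prescribed face degrees they found the local limit, but left the analogue of \eqref{eq:form} as a conjecture \cite{BL2}.

Neither of these tools is available for general matter. For the Ising model, Bousquet-M\'elou, Carrance and Louf \cite{BCL} derived from the KP hierarchy an inequality intended as a first step towards the high genus regime. To our knowledge, the existence of the limiting free energy has remained open even for this model.

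In this paper we prove \eqref{eq:form} for every irreducible model with finitely many states, bounded face degrees and nonnegative local weights. The result covers Ising and Potts models with a field, proper colorings, the hard-core, dimer and six-vertex models, and maps with weights on both face and vertex degrees. The function $f$ is the supremum of an explicit entropy functional.

The proof compares maps of a given genus with a mean-field model in which the genus is not constrained. We regroup the edges of a sparse subtree at random. This has a small effect on the free energy, but afterwards all remaining vertices hang on short geodesic trees, and their presence can be certified by local labels. The labeled polygons are then glued as in a configuration model, which can be counted exactly. Long thin tubes are the only obstacle to finding the sparse subtree, and we remove them by a separate argument. Section \ref{sec:outline} gives an overview.

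\paragraph{Some related work.}
Sharper asymptotics have been obtained from linear recurrences, for one-face maps by Elvey Price, Fang, Louf and Wallner \cite{EFLW} and for one-part monotone Hurwitz numbers by Barazer and Louf \cite{BaL}. Lions \cite{Lions} extended the local limit theorem of \cite{BL1} to triangulations with boundaries. The $(2g)!$ growth of the topological expansion was predicted by Shenker \cite{Shenker}, and its rate is expected to be an instanton action; see \cite{DGZ,MSW} for the predictions and \cite{Eynard} for upper bounds in topological recursion.

Several ingredients of our proof are classical. The encoding of a map by the contour of a spanning tree goes back to Walsh and Lehman \cite{WL}. The idea that a planar structure can be rebuilt from a tree-like one underlies the soficity and treeability theorems of \cite{AHNR,CGMT}, although we do not use these theorems. Our functional is the entropy of a configuration model \cite{Bollobas} with types, as in the work of Bowen \cite{Bowen} and of Bordenave and Caputo \cite{BoC}. The removal of tubes is in the spirit of Kesten's pattern theorem \cite{Kesten}.

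\section{Models and main result}\label{sec:models}

\subsection{Decorated maps}

A \emph{map} with $n$ edges is a set of $2n$ darts with a permutation $\varphi$ and a fixed-point-free involution $\alpha$. Its faces, edges and vertices are the cycles of $\varphi$, $\alpha$ and $\sigma=\varphi\alpha$. A dart $z$ leads from its own vertex to the vertex containing $\alpha z$ and $\varphi z$. Maps are not assumed connected. If there are $V$ vertices, $F$ faces and $k$ components, the total genus $g$ is given by
\[
 V-n+F=2k-2g.
\]
The \emph{dual graph} has the faces as nodes, with one link for each edge. A map is \emph{rooted} if one dart is distinguished, and \emph{labeled} if its darts are $1,\ldots,2n$.

Fix a finite set $\cA$ of colors with a fixed-point-free involution $a\mapsto\bar a$. All our maps are colored: each dart has a color, and the two darts of an edge have opposite colors. A \emph{model} consists of two functions $q$ and $u$ of cyclic words in $\cA$ such that, for some $\Delta$ and $\kappa\ge1$,
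\[
 q\ge0,\qquad q=0\ \text{ on words longer than }\Delta,\qquad
 \kappa^{-1}\le u\le\kappa.
\]
Reading the colors along each face and around each vertex, define
\begin{equation}\label{eq:weight}
 w(M)=\prod_{\text{faces}}q\ \prod_{\text{vertices}}u,
 \qquad Z(n,g)=\sum_M w(M),
\end{equation}
where the sum is over rooted connected maps with $n$ edges and genus $g$, up to isomorphism. We call $M$ \emph{admissible} if $w(M)>0$.

For spins on faces with a symmetric pair interaction $K\ge0$, let the color of a dart record the spins $s,s'$ on its two sides and an orientation of its edge. Then let $q$ enforce consistency within a face and include a factor $\sqrt{K(s,s')/2}$ for each dart. Spins on vertices or edges are encoded in the same way. With $u\equiv1$, the numbers $Z(n,g)$ also include the coefficients of the formal expansion of any multi-matrix model whose polynomial interaction has nonnegative coefficients.

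We make two nondegeneracy assumptions.
\begin{enumerate}
\item[(A1)] There is a connected admissible map $U$ in which every color appears on two edges that are not loops and have different pairs of endpoints.
\item[(A2)] There is a connected admissible map of genus at most one with at least two vertices.
\end{enumerate}
The first is an irreducibility condition. In the examples of the introduction, after unused colors are discarded, a large lattice on a torus verifies both.

Let $\cS=\{(n,g):Z(n,g)>0\}$, and let $\cL$ be the subgroup of $\mathbb Z^2$ generated by $\cS$. It accounts for periodicity; for example, $n$ is a multiple of three for triangulations. Define
\begin{equation}\label{eq:mu}
 \theta_*=\limsup_{n\to\infty,\ (n,g)\in\cS}\frac gn,
 \qquad
 \log\mu=\sup_{c\ge1}\ \liminf_{n\to\infty}\ \frac1n\log
       \max_{|m-n|\le c,\ g\le c}Z(m,g).
\end{equation}
Thus $\mu$ is the growth constant in bounded genus. In Appendix \ref{app} we check that $\theta_*>0$, $0<\mu<\infty$ and
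\begin{equation}\label{eq:crude}
 C^{-n}\le Z(n,g)\le C^n n^{2g}\qquad\text{for }(n,g)\in\cS.
\end{equation}
Here and below, $C$ denotes constants that depend only on the model.

\subsection{The variational formula}\label{sec:formula}

The trial objects in the formula are densities of labeled polygons. The label of a side will describe its position along the contour of a geodesic tree.

\paragraph{Branches.}
Take letters $1,\ldots,\ell$ with a noncrossing partial matching. We require either that $\ell=1$, or that $1$ is matched with $\ell$. Unmatched letters are called \emph{free}. The \emph{height} $h_j$ of a letter $j$ is the number of matched pairs $i<i'$ with $i<j\le i'$. A \emph{branch} $B$ is such a word in which every letter has a color and an integer $h_j'\ge0$ with $|h'_j-h_j|\le1$. Matched letters $i,i'$ must have opposite colors and satisfy $h_i'=h_{i'}$ and $h'_{i'}=h_i$.

Each matched pair $i<i'$ defines a \emph{vertex} $v$ of the branch, consisting of the letters $j\in(i,i']$ with $h_j=h_{i'}$, in increasing order. Let $d(v)\ge1$ be the number of its letters with $h_j'<h_j$, and put
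\[
 \rho(B)=\prod_v\frac{u(v)}{d(v)}.
\]
A \emph{label} is a pair $\lambda=(B,j)$. It inherits a color and the numbers $h(\lambda),h'(\lambda)$ from the letter $j$, and is matched or free accordingly. With an extra symbol $*$, set
\[
 \lin(B,j)=\begin{cases}(B,j),&j>1,\\ *,&j=1,\end{cases}
 \qquad
 \lout(B,j)=\begin{cases}(B,j+1),&j<\ell,\\ *,&j=\ell.\end{cases}
\]

\paragraph{Tiles.}
A \emph{tile} is a word of labels $P=(\lambda_1,\ldots,\lambda_{|P|})$, with an \emph{arrow} $\uparrow$, $\downarrow$ or $\circ$ on each free label, that satisfies the following conditions. Indices are cyclic.
\begin{enumerate}
\item[(T1)] The word of colors has weight $q(P)>0$.
\item[(T2)] We have $h(\lambda_{i+1})=h'(\lambda_i)$ for all $i$, and $\lin(\lambda_{i+1})=\lout(\lambda_i)$ whenever $\lambda_i$ is matched.
\item[(T3)] Either there is exactly one $\uparrow$ and no $\circ$, or there is no $\uparrow$ and at least two $\circ$.
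\end{enumerate}
Its weight is
\[
 \hat q(P)=\frac{q(P)}{|P|}\prod_{i:\ \lambda_i=(B,1)}\rho(B).
\]
The \emph{port} of a free label $\lambda_i$ is the quadruple
\[
 \beta=\bigl(\text{color},\ \text{arrow},\ \lout(\lambda_i),\ \lin(\lambda_{i+1})\bigr).
\]
The \emph{opposite} port $\bar\beta$ is obtained by taking the opposite color, exchanging $\uparrow$ and $\downarrow$, and swapping the last two entries.

\paragraph{The functional.}
Let $x=(x_P)$ be a finitely supported nonnegative vector indexed by tiles, and let $y_\beta=\sum_Px_P\,\#\{\text{ports }\beta\text{ in }P\}$. We call $x$ a \emph{trial} if $y_\beta=y_{\bar\beta}$ for all $\beta$. Define
\begin{align}
 \sn(x)&=\frac12\sum_P|P|\,x_P,\qquad
 \sg(x)=\frac14\sum_\beta y_\beta-\frac12\sum_Px_P,\notag\\
 \Phi(x)&=\sum_Px_P\Bigl(1+\log\frac{\hat q(P)}{x_P}\Bigr)
          +\frac12\sum_\beta y_\beta(\log y_\beta-1),\label{eq:Phi}\\
 \cP(x)&=\Phi(x)+(1-\sn(x))\log\mu,\notag
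\end{align}
with $0\log0=0$. Directly from these definitions,
\begin{equation}\label{eq:scaling}
 \cP(sx)=s\cP(x)+2s\,\sg(x)\log s+(1-s)\log\mu,\qquad s>0.
\end{equation}
Finally, let
\begin{equation}\label{eq:f}
 f(\theta)=\sup\bigl\{\cP(x):\ x\text{ a trial},\ \sn(x)\le1,\ \sg(x)=\theta\bigr\}.
\end{equation}

\begin{theorem}[Free energy in high genus]\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}. The function $f$ is finite and continuous on $(0,\theta_*)$. If $(n,g)\in\cL$, $n\to\infty$ and $g/n\to\theta\in(0,\theta_*)$, then
\begin{equation}\label{eq:main}
 \frac1n\log\frac{Z(n,g)}{n^{2g}}\longrightarrow f(\theta).
\end{equation}
\end{theorem}

The genus $g$ term of the topological expansion is $\sF_g(t)=\sum_nZ(n,g)t^n/(2n)$. Let $t_c$ be the supremum of those $t>0$ for which $(\sF_g(t)/(2g)!)^{1/g}$ is bounded in $g\ge1$. By \eqref{eq:crude} and the inequality $n^{2g}\le(2g)!\,e^n$, we have $t_c>0$.

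\begin{corollary}[Growth of the topological expansion]\label{cor:growth}
For every $0<t<t_c$, as $g\to\infty$ along the second coordinates of $\cL$,
\begin{equation}\label{eq:growth}
 \frac1{2g}\log\frac{\sF_g(t)}{(2g)!}\longrightarrow
 \sup_{0<\theta<\theta_*}\Bigl(\frac{f(\theta)+\log t}{2\theta}+1-\log2\theta\Bigr).
\end{equation}
\end{corollary}

\begin{remark}
The formula is variational, and we do not evaluate it in closed form. As a check of the normalization, consider plain triangulations: $\cA=\{a,\bar a\}$, $u\equiv1$, and $q=2^{-3/2}$ on words of length three. Give density $1/12$ to each of the eight tiles with one-letter branches, $h'=0$ and arrows $\circ$. Then $\sn=1$, $\sg=1/6$ and $\Phi=\frac13\log(2/e)$. After the change from faces to edges, this is the value at maximal genus found in \cite{BL1}.
\end{remark}

\section{Tilings and marked maps}\label{sec:tilings}

A \emph{tiling} on the darts $1,\ldots,2n$ consists of a permutation $\varphi$, a starting dart in each of its cycles, a tile written along each cycle from its starting dart, and a perfect matching of the free darts that joins opposite ports. Its weight is the product of the weights $\hat q(P)$. The numbers $\nu=(\nu_P)$ of tiles of each kind form an integer trial, with port counts $m_\beta$. The total weight of the tilings with given $\nu$, divided by $(2n)!$, is
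\[
 \cN(\nu)=\prod_P\frac{\hat q(P)^{\nu_P}}{\nu_P!}\prod_{\{\beta,\bar\beta\}}m_\beta!\,.
\]
If $\nu$ is supported on a fixed finite set of tiles and $n=O(N)$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
 \log\cN(\nu)=2\sg(\nu)\log N+N\Phi(\nu/N)+O(\log N).
\end{equation}

We now relate tilings to maps. For a forest $\Gamma$ in a map, let $\pi_\Gamma$ be the permutation equal to $\varphi$ on the darts of $\Gamma$ and to $\sigma$ on all other darts. This is the \emph{contour} of $\Gamma$. It has one cycle for each tree of $\Gamma$, isolated vertices included. The cycle lists all darts at the vertices of the tree, and the edges of the tree form noncrossing pairs along it.

A \emph{marked map} is a triple $(M,S,\Gamma)$. Here $M$ is admissible, $S$ is a set of vertices meeting every component, and $\Gamma$ is a \emph{geodesic forest}: each vertex $v\notin S$ selects one of the $d(v)$ darts that lead from $v$ to a vertex closer to $S$. There are $\prod_{v\notin S}d(v)$ such forests.

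Cut the cycles of $\pi_\Gamma$ just before each dart at a vertex of $S$. Every resulting word is a branch, in which the matched pairs are the edges of $\Gamma$, and $h,h'$ are the distances to $S$ from the two ends of a dart. This gives every dart a label. The labels along a face satisfy (T1) and (T2). Apart from the arrows, the two darts of a free edge have opposite ports. If arrows are chosen so that (T3) holds and these ports are opposite, and starting darts are chosen, we obtain a tiling.

\begin{lemma}[Tilings are marked maps]\label{lem:dictionary}
Every tiling arises in this way from a unique labeled marked map $(M,S,\Gamma)$. If $M$ has $k$ components and total genus $g$, then
\begin{equation}\label{eq:genus}
 \sn(\nu)=n,\qquad 2\sg(\nu)=2g-2k+|S|,
\end{equation}
and the weight of the tiling is
\begin{equation}\label{eq:tilingweight}
 w(M)\ \prod_{v\in S}\frac1{u(v)}\ \prod_{v\notin S}\frac1{d(v)}\ \prod_{\rm faces}\frac1{\deg}.
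\end{equation}
\end{lemma}
\begin{proof}
Let $\alpha_0$ be the matching of the free darts, extended by the identity, and put $\pi=\varphi\alpha_0$. For every dart $z$, the labels satisfy $\lin(\pi z)=\lout(z)$. For matched darts this is (T2), and for free darts it holds because the ports are opposite. Hence every cycle of $\pi$ is a concatenation of complete branches. Pair the matched darts as prescribed by their branches. This completes $\alpha_0$ to an involution $\alpha$ and defines $M$, which is admissible by (T1).

We have $\sigma z=\pi z$ for free darts and $\sigma z=\pi\alpha z$ for matched darts. Therefore the vertices of $M$ are the vertices of the branches, together with one vertex for each cycle of $\pi$, formed by the first letters of its branches. Let $S$ be the set of vertices of the second kind, and let $\Gamma$ be the set of matched edges.

The height is constant on vertices and vanishes exactly on $S$. By (T2), each dart $z$ leads to a vertex of height $h'(z)$, so the height changes by at most one along an edge. Every vertex outside $S$ has exactly one edge of $\Gamma$ leading to a lower height. It follows that the height is the distance to $S$, that $\Gamma$ is a geodesic forest, and that the two meanings of $d(v)$ agree. Since $\pi=\pi_\Gamma$, the labels are those of $(M,S,\Gamma)$. Every step of the construction was forced, which gives uniqueness.

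Formula \eqref{eq:tilingweight} follows from the definition of $\hat q$. Finally, $2\sg(\nu)$ is the number of free edges minus the number of faces, that is, $n-(V-|S|)-F$. Euler's formula gives \eqref{eq:genus}.
\end{proof}

The last two products in \eqref{eq:tilingweight} cancel the sums over forests and over starting darts. It remains to understand the arrows. Let $G$ be the subgraph of the dual graph formed by all faces and the free edges.

\begin{lemma}[Arrows]\label{lem:arrows}
\begin{enumerate}
\item[(a)] In a tiling, no component of $G$ is a tree.
\item[(b)] A marked map has at most $3^{|S|}$ valid choices of arrows.
\item[(c)] Suppose that $M$ is connected, $g\ge1$, and $S$ is the vertex set of a subtree $X$. Then there is a valid choice of arrows in which every dart of $X$ has a port of the form $(a,\circ,*,*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Assign an edge with arrows $\uparrow,\downarrow$ to the face of its dart $\uparrow$, and split an edge with arrows $\circ$ equally between its two ends. By (T3), every face receives at least one edge in total. So each component has at least as many edges as faces.

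(b) Each of the $|S|$ cycles of $\pi_\Gamma$ stays in one component of $G$, so $G$ has at most $|S|$ components. In a given component, follow the arrows $\uparrow$. If this leads from some face into a directed cycle, then the set of faces leading into that cycle is closed under adjacency. The component then has exactly one cycle, and the arrows are determined by its two possible orientations. Otherwise, the edges with arrows $\circ$ form a subgraph of minimum degree at least two, to which trees are attached. This subgraph is the $2$-core of the component, and all other edges point towards it. There are thus at most three choices for each component.

(c) The union $\Gamma\cup X$ is a spanning tree of $M$. The remaining edges form a spanning subgraph $G_0$ of $G$. It is connected, because the contour of $\Gamma\cup X$ is a single cycle, and it has $F-1+2g\ge F$ edges.

As long as some face has exactly one remaining free dart, and this dart is not in $X$, give it the arrow $\uparrow$, give its partner the arrow $\downarrow$, and delete this face and this edge. At the end, give the arrow $\circ$ to all remaining free darts, which include those of $X$. The remaining part of $G_0$ is connected and contains a cycle. Hence every remaining face has a remaining dart outside $X$, and therefore at least two remaining darts. So (T3) holds. If $z$ is a dart of $X$, then $z$ is a one-letter branch and $\varphi z$ is the first letter of a branch, which gives the stated port.
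\end{proof}

In particular, take a connected admissible map with $g\ge1$, mark one vertex, and divide the tile counts by $n$. By \eqref{eq:genus}, the resulting trial has $\sg=(2g-1)/(2n)$. Hence
\begin{equation}\label{eq:xplus}
 \text{for every $\theta<\theta_*$ there is a trial $x^+$ with $\sn(x^+)=1$ and $\sg(x^+)>\theta$.}
\end{equation}

\section{Outline of the proof}\label{sec:outline}

\paragraph{From tilings to maps.}
Prescribing the genus means prescribing the number of vertices. If plain polygons are glued at random, very few vertices appear, since each one requires a short cycle in the dual graph. In a tiling, the vertices outside $S$ are closed by the labels, whichever matching is chosen, while a random matching produces only $o(n)$ vertices in $S$. By \eqref{eq:genus}, the genus is then $\sg(\nu)+o(n)$. Each map is obtained in a subexponential number of ways, so \eqref{eq:stirling} gives the lower bound. This is done in Section \ref{sec:lower}.

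\paragraph{From maps to tilings.}
For the upper bound we need branches of bounded length, so that only finitely many tiles occur. This forces us to mark a positive fraction of the vertices. By \eqref{eq:genus} and \eqref{eq:stirling}, each marked vertex then contributes an unwanted factor $n$ to the number of tilings. We recover these factors by taking $S$ to be the vertex set of a tree with $m$ edges. Re-pairing the darts of this tree gives about $m!$ tilings, and the original pairing can be found again at a cost $4^m$ because it is noncrossing. This is done in Section \ref{sec:skeleton}.

\paragraph{Tubes.}
The last argument needs a sparse tree that passes close to every vertex. Such a tree may fail to exist, but only if the map contains many long thin tubes. In Section \ref{sec:tubes} we shorten these tubes. A piece of a tube can be repeated any number of times without changing the genus, or else it adds genus without the corresponding factor $n^2$. In the first case its weight is controlled by $\mu$, and in the second it is negligible. This is the origin of the term $(1-\sn(x))\log\mu$ in the functional.

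\section{The lower bound}\label{sec:lower}

\subsection{Joining maps}

Let $s_U=(n_U,g_U)$ be the size and genus of the map $U$ in (A1).

\begin{lemma}[Joining two maps]\label{lem:join}
We have $\cS+s_U\subseteq\cS$. Moreover, if $(n,g)=(n_1,g_1)+(n_2,g_2)+s_U$, then
\begin{equation}\label{eq:join}
 Z(n,g)\ge C^{-1}n^{-4}\,Z(n_1,g_1)\,Z(n_2,g_2).
\end{equation}
\end{lemma}
\begin{proof}
Let $z'$ be the root of a connected map $M_1$, and let $z$ be a dart of $U$ of the same color whose edge is not a loop. Exchange the partners of $z$ and $z'$. This multiplies $\sigma$ by the transpositions $(z\ z')$ and $(\alpha z\ \alpha z')$. Each of them merges two vertices, because $z$ and $\alpha z$ lie at different vertices of $U$. An edge that is not a loop is not a bridge of the dual graph, so the new map is connected. By Euler's formula, its genus is $g_1+g_U$. This proves the first claim.

The only vertices of $U$ that may have been identified are the two ends of $z$. By (A1), every color therefore still appears on an edge of $U$ that is not a loop, and we can attach a second map $M_2$ in the same way. The weight of the result is at least $\kappa^{-12}w(U)w(M_1)w(M_2)$. Root it at a fixed dart of $U$. Then $M_1$ and $M_2$ are determined by the result and the four darts used, which gives \eqref{eq:join}.
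\end{proof}

\begin{lemma}[Attainable sizes]\label{lem:lattice}
If $(n,g)\in\cL$, $n\to\infty$ and $g/n\to\theta\in(0,\theta_*)$, then eventually $(n,g)\in\cS$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:join}, $\cS'=\cS+s_U$ is a semigroup contained in $\cS$. It contains $2s_U$ and $3s_U$, so it generates $\cL$. Since $\mu>0$ and $\theta<\theta_*$, it contains vectors $s_-$ and $s_+$ with slopes below and above $\theta$. The group $\cL/(\mathbb Zs_-+\mathbb Zs_+)$ is finite, so every class has a representative in $\cS'$. Subtracting from $(n,g)$ a fixed representative of its class leaves an integer combination of $s_-$ and $s_+$. For large $n$ both coefficients are positive.
\end{proof}

\subsection{Gluing tiles at random}

\begin{proposition}\label{prop:glue}
Fix a trial $x\ne0$. For every large real $T$ there is a pair
\[
 (n,g)=T\bigl(\sn(x),\sg(x)\bigr)+O(T^{3/4})
\]
such that
\[
 \log Z(n,g)\ge2T\sg(x)\log T+T\Phi(x)-O(T^{3/4}\log T).
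\]
The implied constants may depend on $x$.
\end{proposition}
\begin{proof}
The trials with the same support as $x$ form an open cone in a rational subspace. We can therefore choose an integer trial $\nu=Tx+O(1)$ with this support. Every port that occurs then occurs at least $cT$ times, for some $c>0$.

\emph{There are few marked vertices.}
Fix the faces and their tiles, and choose the matching of opposite ports uniformly. Starting from a dart $z$, follow $\pi$ for $r=\lceil T^{1/3}\rceil$ steps, revealing the partner of a free dart when it is first needed. Each revealed partner is uniform among at least $cT-r$ darts, and at most $\Delta(r+1)$ of these lie in faces already visited. So, with probability $1-O(r^2/T)$, every revealed partner lies in a new face.

On this event the cycle of $\pi$ through $z$ is longer than $r$. Indeed, the visited faces and revealed edges form a tree. Let $\alpha_1$ be the revealed matching, extended by the identity. Each revealed edge merges two cycles, so $\varphi\alpha_1$ is a single cycle on the darts of the visited faces. If the orbit of $z$ closed within $r$ steps, it would coincide with this cycle. All free darts of the visited faces would then be revealed, and the tree would be a component of $G$. This contradicts Lemma \ref{lem:arrows}(a).

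The expected number of cycles of $\pi$ of length at most $r$ is thus $O(r^2)$, and there are $O(T/r)$ longer cycles. Hence $|S|$ has expectation $O(T^{2/3})$. All tilings with counts $\nu$ have the same weight, so at least half of $\cN(\nu)$ comes from tilings with $|S|\le T^{3/4}$.

\emph{Forgetting the labels.}
For a given labeled map $M$, there are $T^{O(T^{3/4})}$ sets $S$ of this size. By \eqref{eq:tilingweight} and Lemma \ref{lem:arrows}(b), the tilings with given $(M,S)$ have total weight at most $(3\kappa)^{|S|}w(M)$. By \eqref{eq:genus}, every map that occurs has $k\le|S|\le T^{3/4}$ components and total genus $\sg(\nu)+O(T^{3/4})$.

The labeled connected maps with $n_i$ edges and genus $g_i$ have total weight $(2n_i-1)!\,Z(n_i,g_i)$. Decomposing $M$ into components, we get
\[
 \cN(\nu)\le T^{O(T^{3/4})}\sum\ \prod_{i=1}^kZ(n_i,g_i).
\]
The sum is over $k\le T^{3/4}$ and over lists with $\sum n_i=\sn(\nu)$ and $\sum g_i=\sg(\nu)+O(T^{3/4})$. It has $T^{O(T^{3/4})}$ terms. Take the largest one and apply \eqref{eq:join} $k-1$ times. Together with \eqref{eq:stirling}, this proves the proposition.
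\end{proof}

\subsection{Prescribing the size and the genus}

\begin{proposition}[Lower bound]\label{prop:lower}
If $(n,g)\in\cL$, $n\to\infty$ and $g/n\to\theta\in(0,\theta_*)$, then
\[
 \liminf\frac1n\log\frac{Z(n,g)}{n^{2g}}\ge f(\theta).
\]
\end{proposition}
\begin{proof}
First fix a trial $x$ with $\sn(x)\le1$ and $\sg(x)>\theta$, and a number $\eta<\log\mu$. Put
\[
 s=\frac{\theta}{\sg(x)}<1,\qquad n_0=n-n^{9/10},\qquad
 T=\frac{g\,n_0}{n\,\sg(x)},
\]
so that $T/n\to s$. Let $(n_1,g_1)$ be the pair given by Proposition \ref{prop:glue}. By \eqref{eq:mu}, there is a pair with $n_2=n_0-n_1+O(1)$, $g_2=O(1)$ and $Z(n_2,g_2)\ge e^{\eta n_2-O(1)}$. The remainder
\[
 (n_3,g_3)=(n,g)-(n_1,g_1)-(n_2,g_2)-2s_U
          =n^{9/10}(1,g/n)+O(n^{3/4})
\]
belongs to $\cL$. By Lemma \ref{lem:lattice} and \eqref{eq:crude}, $Z(n_3,g_3)\ge e^{-o(n)}$.

Apply \eqref{eq:join} twice, and use $2T\sg(x)\log T=2g\log n+2g\log s+o(n)$. We obtain
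\[
 \liminf\frac1n\log\frac{Z(n,g)}{n^{2g}}
 \ge s\Phi(x)+2\theta\log s+(1-s\,\sn(x))\eta.
\]
As $\eta\uparrow\log\mu$, the right side tends to $\cP(sx)$, by \eqref{eq:scaling}.

Now let $x$ be a trial with $\sn(x)\le1$ and $\sg(x)=\theta$. Apply the preceding bound to $(1-t)x+tx^+$, with $x^+$ as in \eqref{eq:xplus}, and let $t\downarrow0$. Since $\cP$ is continuous on vectors with a fixed finite support, the lower limit is at least $\cP(x)$.
\end{proof}

\section{Maps with a sparse skeleton}\label{sec:skeleton}

Fix $0<\epsilon<1/10$ and an integer $L\ge1$, and let $N$ be large. A \emph{skeleton} of a connected map is a subtree with at most $\epsilon N$ edges such that every vertex of the map is within distance $L$ of it. Let $\Zs(n,g)$ be the part of $Z(n,g)$ that comes from maps with a skeleton.

\begin{proposition}[Comparison with tilings]\label{prop:skeleton}
For all sufficiently large $N$, and all $n\le N$ and $g\ge1$ with $\Zs(n,g)>0$, there is a trial $x$ such that $\sn(x)=n/N$, $|\sg(x)-g/N|\le2\epsilon$ and
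\begin{equation}\label{eq:skeleton}
 \frac1N\log\frac{\Zs(n,g)}{N^{2g}}\le\Phi(x)+C\epsilon\log\frac1\epsilon.
\end{equation}
The constant $C$ does not depend on $\epsilon$ or $L$.
\end{proposition}
\begin{proof}
Consider a labeled admissible map $M$ with a skeleton. It has at most $\epsilon N/L$ vertices of degree greater than $2L/\epsilon$. Attach each of them to the skeleton by a path of length at most $L$. This gives a subtree $X$ with $m\le2\epsilon N$ edges. Fix one such $X$ for every $M$, and let $S$ be its vertex set.

Every vertex outside $S$ has degree at most $2L/\epsilon$ and distance at most $L$ from $S$. Hence, for every geodesic forest $\Gamma$, the lengths of the branches are bounded in terms of $\epsilon$ and $L$. Only finitely many tiles can occur. Choose the arrows as in Lemma \ref{lem:arrows}(c). By \eqref{eq:tilingweight}, summing over $\Gamma$ and the starting darts gives tilings of total weight at least $\kappa^{-m-1}w(M)$. By \eqref{eq:genus}, their tile counts satisfy
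\begin{equation}\label{eq:nuconstraint}
 \sn(\nu)=n,\qquad 2\sg(\nu)=2g-1+m.
\end{equation}

\emph{Re-pairing the tree.}
Let $Y$ be the set of the $2m$ darts of $X$. Their ports depend only on their colors. So every pairing of $Y$ that joins opposite colors gives a tiling with the same tiles and the same weight. If $X$ has $m_a$ edges with colors $\{a,\bar a\}$, the number of these pairings is
\[
 \prod_{\{a,\bar a\}}m_a!\ge\frac{m!}{|\cA|^m}.
\]

Conversely, suppose that we know the new tiling and the set $Y$. The contour of the spanning tree $\Gamma\cup X$ of $M$ equals $\varphi$ on $Y$ and on the matched darts, and is determined by the unchanged part of the matching elsewhere. It is therefore known. The original pairing of $Y$ is noncrossing along this contour, so there are at most $4^m$ possibilities for it. Thus, for given $m$, each new tiling comes from at most $\binom{2n}{2m}4^m$ original ones.

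\emph{Counting.}
The labeled maps with a skeleton have total weight $(2n-1)!\,\Zs(n,g)$. Comparing the two counts gives
\[
 \frac{\Zs(n,g)}{2n}\le\sum_{m\le2\epsilon N}
   \frac{\kappa^{m+1}(4|\cA|)^m}{m!}\binom{2n}{2m}\sum_\nu\cN(\nu),
\]
where $\nu$ is supported on our finite set of tiles and satisfies \eqref{eq:nuconstraint}. The number of terms is polynomial in $N$. Take the largest term, and put $x=\nu/N$. By \eqref{eq:stirling},
\[
 \cN(\nu)\le N^{2g+m}\exp\bigl(N\Phi(x)+O(\log N)\bigr).
\]
For $m\le2\epsilon N$, both $N^m/m!$ and $\binom{2n}{2m}$ are at most $\exp(C\epsilon\log(1/\epsilon)N)$. This proves \eqref{eq:skeleton}, and the conditions on $x$ follow from \eqref{eq:nuconstraint}.
\end{proof}

\section{Removing tubes}\label{sec:tubes}

\subsection{Regions and collars}

A \emph{region} $A$ of a connected admissible map is a nonempty proper set of faces that is connected in the dual graph. Its \emph{boundary} $\partial A$ is the set of its darts whose partners lie outside $A$. We always equip $\partial A$ with a numbering. Let $\psi_A$ be the permutation of the darts of $A$ equal to $\varphi$ on $\partial A$ and to $\sigma$ elsewhere. The \emph{type} $b$ of $A$ records, in terms of the numbering, the colors of the boundary darts and the first-return permutation of $\psi_A$ on $\partial A$. We write $|b|=|\partial A|$.

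The cycles of $\psi_A$ that avoid $\partial A$ are the vertices lying entirely in $A$. We call them \emph{inner}. Any other orbit of $\sigma$ enters $A$ at a dart $\varphi z$ with $z\in\partial A$, and follows $\psi_A$ until it returns to $\partial A$. The place where it leaves is determined by $z$ and the type. Consequently, replacing $A$ by another region of the same type gives a connected admissible map with the same number of non-inner vertices.

Suppose that $A\subset A'$ are regions of the same type $b$ with disjoint boundaries. We call $Q=A'\setminus A$ a \emph{collar} of type $b$. It is considered up to isomorphism, together with its numbered entrance darts $\alpha(\partial A)$ and exit darts $\partial A'$. Let $|Q|$ be half the number of its darts. Let $w(Q)$ be the product of the weights of its faces and of those of its vertices that are not incident to an entrance or exit edge.

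A collar of type $b$ can be inserted along the boundary of any region $\widetilde A$ of type $b$. By the preceding description of the orbits, $\widetilde A\cup Q$ is again a region of type $b$, and the number of new inner vertices does not depend on $\widetilde A$. So the insertion adds $|Q|$ edges and changes the genus by an integer $\gamma(Q)$ that depends only on $Q$. Since it can be repeated indefinitely, $\gamma(Q)\ge0$. At most $2|b|$ old vertices and $4|b|$ new ones are incident to the cut edges. Hence the weight of the map is multiplied by $w(Q)$, up to a factor between $\kappa^{-6|b|}$ and $\kappa^{6|b|}$.

\begin{lemma}[Collars that add no genus]\label{lem:collar}
For every type $b$ and $s\ge1$, the total weight $W$ of the collars of type $b$ with $|Q|=s$ and $\gamma(Q)=0$ satisfies
\[
 W\le(2e\kappa^6s)^{|b|}\mu^s.
\]
\end{lemma}
\begin{proof}
Fix a rooted connected admissible map $M_0$, with $n_0$ edges and genus $g_0$, that has a region $A_0$ of type $b$ not containing the root. Insert $k$ such collars in succession, and put $A_i=A_{i-1}\cup Q_i$. The result has $n=n_0+ks$ edges and genus $g_0$.

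Suppose that we know the resulting map, the numbered set $\partial A_0$, and the set $\partial A_1\cup\cdots\cup\partial A_k$ with the number of each dart. Cut all the corresponding edges. Then $Q_i$ is the union of the pieces containing the partners of $\partial A_{i-1}$, and the specified darts in $Q_i$ form $\partial A_i$. So the sequence of collars is determined. The number of possible data is at most
\[
 (2n)^{|b|}\binom{2n}{k|b|}|b|^{k|b|}\le(2n)^{|b|}(2en/k)^{k|b|}.
\]
Therefore
\[
 Z(n_0+ks,g_0)\ge w(M_0)\,(2n)^{-|b|}
       \Bigl(\frac{W}{(2e\kappa^6n/k)^{|b|}}\Bigr)^k.
\]
Let $k\to\infty$ and use the definition \eqref{eq:mu} of $\mu$.
\end{proof}

\subsection{A skeleton or many collars}

Fix $0<\epsilon<1/10$. Let $\ell=\lceil40\Delta^2/\epsilon\rceil$, and let $\tau$ be the number of types with $|b|\le\ell$. For an integer $r\ge10\tau$, put
\[
 L=(2r+1)\Delta,\qquad j=\Bigl\lfloor\frac{\epsilon N}{20\Delta r}\Bigr\rfloor.
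\]

\begin{lemma}\label{lem:dichotomy}
Let $N$ be sufficiently large, and let $M$ be a rooted connected admissible map with at most $N$ edges and no skeleton. Then $M$ has $j$ pairs of regions $A_i\subset A_i'$, where the $A_i'$ are disjoint and avoid the root, such that each $Q_i=A_i'\setminus A_i$ is a collar with
\begin{equation}\label{eq:collarsize}
 |b|\le\ell,\qquad \frac r{5\tau}\le|Q_i|\le\ell r.
\end{equation}
\end{lemma}
\begin{proof}
Take a maximal set of faces at mutual distances greater than $2r$ in the dual graph, and let $J$ be its size. Every face is within distance $2r$ of this set. Its members can be joined by $J-1$ dual paths of length at most $4r+1$, which gives a connected set of at most $5rJ$ faces. The edges of these faces form a connected subgraph of $M$ with at most $5\Delta rJ$ edges, and every vertex of $M$ is within distance $L$ of it. Since $M$ has no skeleton, $J>\epsilon N/(5\Delta r)$.

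The dual balls of radius $r$ around the $J$ faces are disjoint, and $M$ has at most $2N$ faces. So at least $J/2$ of these balls have at most $4N/J$ faces, and hence at most $\ell r/2$ darts. Choose $j$ such balls that avoid the root.

In one of them, the concentric balls of radii $0,\ldots,r-1$ are regions with disjoint boundaries. At least $r/2$ of these boundaries have size at most $\ell$. Number them arbitrarily. Some type then occurs at least $r/(2\tau)$ times. Its first and last occurrences bound a collar with at least $r/(2\tau)-1$ faces, which gives \eqref{eq:collarsize}.
\end{proof}

\begin{proposition}[Reduction to maps with a skeleton]\label{prop:tubes}
For every $0<\epsilon<1/10$ there is $L$ such that, for all sufficiently large $N$ and all $g$,
\begin{equation}\label{eq:tubes}
 Z(N,g)\le2\max_{n'\le N,\ g'\le g}\Zs(n',g')\,N^{g-g'}(\mu e^\epsilon)^{N-n'}.
\end{equation}
\end{proposition}
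\begin{proof}
Let $M$ be as in Lemma \ref{lem:dichotomy}, with $n$ edges and genus $g$. Replace every $A_i'$ by $A_i$. The result is a rooted connected admissible map $M'$ with $n-\sum|Q_i|$ edges and genus $g-\sum\gamma(Q_i)$, and
\[
 w(M)\le w(M')\prod_{i=1}^j\kappa^{6\ell}w(Q_i).
\]
To recover $M$, specify in $M'$ the set $\bigcup_i\partial A_i$ and the number of each of its darts. The regions $A_i$ are the pieces containing these darts after the corresponding edges are cut. Order the regions by a fixed rule, and list their collars. The set has at most $\ell j$ elements, so for large $r$ the number of choices for the set and the numbers is at most
\[
 (2eN/j)^{\ell j}\le(C_\epsilon r)^{\ell j}.
\]

Put
\[
 \zeta(n,g)=Z(n,g)\,N^{-g}(\mu e^\epsilon)^{-n},
\]
and define $\zeta_{\rm sk}$ from $\Zs$ in the same way. Summing over $M'$ and the lists of collars gives, for $n\le N$,
\begin{equation}\label{eq:renewal}
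 \zeta(n,g)\le\zeta_{\rm sk}(n,g)+\Lambda^j\max_{n'\le n,\ g'\le g}\zeta(n',g'),
\end{equation}
where
\[
 \Lambda=(C_\epsilon\kappa^6r)^\ell\sum_Qw(Q)\,N^{-\gamma(Q)}(\mu e^\epsilon)^{-|Q|}
\]
and the sum is over the finitely many collars satisfying \eqref{eq:collarsize}.

By Lemma \ref{lem:collar}, the collars with $\gamma(Q)=0$ contribute to $\Lambda$ at most
\[
 (C_\epsilon\kappa^6r)^\ell\,\tau\sum_{s\ge r/(5\tau)}(2e\kappa^6s)^\ell e^{-\epsilon s}.
\]
Since $\ell$ and $\tau$ depend only on $\epsilon$, we can fix $r$ so large that this is at most $1/4$. This also fixes $L$. The other collars contribute $O(1/N)$. Hence $\Lambda^j\le1/2$ for large $N$. Taking the maximum of \eqref{eq:renewal} over all sizes at most $N$ and all genera at most $g$ gives $\max\zeta\le2\max\zeta_{\rm sk}$, which implies \eqref{eq:tubes}.
\end{proof}

\section{Proof of the variational formula}\label{sec:proof}

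\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{1. Continuity of $f$.}
By Proposition \ref{prop:lower} and \eqref{eq:crude}, $f$ is bounded above on $(0,\theta_*)$. Rescaling the trials in \eqref{eq:xplus} shows that it is locally bounded below. Let $0<\theta_1<\theta_2<\theta_*$. By \eqref{eq:scaling},
\begin{equation}\label{eq:down}
 f(\theta_1)\ge sf(\theta_2)+2\theta_1\log s+(1-s)\log\mu,
 \qquad s=\theta_1/\theta_2.
\end{equation}
For the other direction, fix $x^+$ as in \eqref{eq:xplus} with $\sg(x^+)>\theta_2$, and consider the trials $(1-t)x+tx^+$. The first sum in \eqref{eq:Phi} is concave. In the second sum, use
\[
 (y+y')\log(y+y')\ge y\log y+y'\log y',
 \qquad \frac12\sum_\beta y_\beta\le\sn(x)\le1.
\]
With $t=(\theta_2-\theta_1)/(\sg(x^+)-\theta_1)$, this gives
\begin{equation}\label{eq:up}
 f(\theta_2)\ge(1-t)f(\theta_1)+t\cP(x^+)+t\log t+(1-t)\log(1-t).
\end{equation}
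Inequalities \eqref{eq:down} and \eqref{eq:up} imply that $f$ is continuous.

\emph{2. The upper bound.}
Let $N\to\infty$ and $g/N\to\theta\in(0,\theta_*]$, and put
\[
 H=\limsup\frac1N\log\frac{Z(N,g)}{N^{2g}}.
\]
We will show that
\begin{equation}\label{eq:upper}
 H\le\liminf_{\theta'\uparrow\theta}f(\theta').
\end{equation}
We may assume that $H>-\infty$ and pass to a subsequence that attains it. Fix $\epsilon<\min(1/10,\theta/2)$. By Proposition \ref{prop:tubes}, for some $n'\le N$ and $g'\le g$,
\[
 \frac{Z(N,g)}{N^{2g}}\le2\,\frac{\Zs(n',g')}{N^{2g'}}\,N^{-(g-g')}(\mu e^\epsilon)^{N-n'}.
\]
If $g-g'>\epsilon N$, the right side is at most $C^NN^{-\epsilon N}$ by \eqref{eq:crude}. For large $N$ this contradicts $H>-\infty$. So $g-g'\le\epsilon N$, and in particular $g'\ge1$. Proposition \ref{prop:skeleton}, applied for one large $N$, now gives a trial $x_\epsilon$ with
\[
 \sn(x_\epsilon)\le1,\qquad|\sg(x_\epsilon)-\theta|\le4\epsilon,\qquad
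 \cP(x_\epsilon)\ge H-C\epsilon\log\frac1\epsilon.
\]
Fix $0<\theta'<\theta$. Rescale $x_\epsilon$ so that $\sg=\theta'$, and let $\epsilon\downarrow0$. By \eqref{eq:scaling},
\[
 f(\theta')\ge sH+2\theta'\log s+(1-s)\log\mu,\qquad s=\theta'/\theta.
\]
Letting $\theta'\uparrow\theta$ proves \eqref{eq:upper}. For $\theta<\theta_*$, the right side of \eqref{eq:upper} equals $f(\theta)$. Together with Proposition \ref{prop:lower}, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
The lattice $\cL$ has rank two, since it contains the vectors $s_\pm$ from the proof of Lemma \ref{lem:lattice}. So, for every $\theta\in(0,\theta_*)$ and every $g$ under consideration, there is $n=g/\theta+O(1)$ with $(n,g)\in\cL$. Keep only this term of $\sF_g(t)$. Theorem \ref{thm:main} and Stirling's formula give the lower bound in \eqref{eq:growth}.

For the upper bound, choose $t<t'<t_c$. The terms with $n>Kg$ have sum at most $(t/t')^{Kg}\sF_g(t')$. By the definition of $t_c$ and the lower bound just proved, they are negligible when $K$ is large. There are at most $Kg$ other terms. Along a subsequence, the largest of them has $g/n\to\theta\in[1/K,\theta_*]$, and \eqref{eq:upper} bounds its contribution by the supremum in \eqref{eq:growth}.
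\end{proof}

\appendix
\section{Elementary bounds}\label{app}

\paragraph{Proof of \eqref{eq:crude}.}
An admissible map with $n$ edges has weight between $C^{-n}$ and $C^n$, and an uncolored map has at most $|\cA|^n$ colorings. It remains to count rooted uncolored maps. Choose a spanning tree, and list all $2n$ darts along its contour, starting at the root. The map is determined by the positions of the darts of the tree, their noncrossing pairing, and the pairing of the remaining darts. The first two choices contribute at most $16^n$. The third is a rooted one-vertex map of genus $g$ with at most $n$ edges, obtained by contracting the tree.

The number $\varepsilon_g(n)$ of such maps with $n$ edges satisfies the Harer--Zagier recursion \cite{HZ},
\[
 (n+1)\varepsilon_g(n)=(4n-2)\,\varepsilon_g(n-1)
       +(n-1)(2n-1)(2n-3)\,\varepsilon_{g-1}(n-2).
\]
Hence $\varepsilon_g(n)\le4\varepsilon_g(n-1)+4n^2\varepsilon_{g-1}(n-2)$, and induction gives $\varepsilon_g(n)\le8^nn^{2g}$. This proves \eqref{eq:crude}, and also that $\mu<\infty$.

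\paragraph{Positivity of $\mu$ and $\theta_*$.}
A cover of an admissible map that is branched only over vertices has the same face words, so it is admissible. The map in (A2) has connected cyclic covers of every degree with the same genus: they are unbranched for a torus, and branched over two vertices for a sphere. By the lower bound in \eqref{eq:crude}, $\mu>0$.

The map $U$ in (A1) has at least three vertices. For odd $k$, it has a cyclic cover of degree $k$ with monodromies $1,1,-2$ around three of them. By the Riemann--Hurwitz formula, this cover has genus at least $(k-1)/2$. Hence $\theta_*>0$.

\end{document}
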